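# Sharp asymptotics for triangle lower tails in the critical window

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the number of triangles in $G(n,p)$ with $p=c/\sqrt n$. Lower-tail probabilities of $X$ were known up to a factor $\exp(o(n^{3/2}))$. We obtain asymptotics up to a factor $1+o(1)$ for $\mathbb P(X=0)$ for every $c$, and for $\mathbb P(X\le\eta\,\mathbb EX)$ in a range that includes every $c$ when $\eta\ge0.0187$. We deduce that the ordered phase dominates at the critical point for triangle-freeness, as conjectured by Jenssen, Perkins, Potukuchi and Simkin. The transition takes place in a window of width $n^{-2}$ in $p$, with a logistic profile.

## 1. Introduction

### 1.1. Previous results

Jenssen, Perkins, Potukuchi and Simkin [1] found $\lim n^{-3/2}\log\mathbb P(X\le\eta\,\mathbb EX)$ when $c^2(1-\eta/\eta^*)<1/e$, where $\eta^*\approx0.4993$. They extended their method in [2].

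Kwan and Pham [4] proved a variational formula for this limit for all $c$ and $\eta$. The case $\eta=0$ was proved independently in [3], together with a structure theorem. Kwan and Pham solved the variational problem for $\eta=0$ and found a single, first-order, phase transition at $c_*=4.3408\ldots$. Huang and Li [5] classified the optimal graphons at every triangle density.

These results determine probabilities only up to a factor $\exp(o(n^{3/2}))$. In particular, the rate function cannot decide which phase dominates at $c_*$. The last part of [1, Conjecture 1] predicts that the ordered phase does.

Asymptotics up to a factor $1+o(1)$ were known only outside the window:

- for $\mathbb P(X=0)$, when $p\le n^{-1/2-\delta}$ [6, 7] or $p\ge C\sqrt{\log n/n}$ [8, 9];
- for general lower tails, when $p=o(n^{-2/3})$ [10].

### 1.2. New results

Let $s\in[0,1]$ and $\zeta=1-s$. We use $0^0=1$, so $\mathbb Es^X=\mathbb P(X=0)$ at $s=0$. Put $\ell(y)=\log(1+y)-y+y^2/2$. For a matrix $M$ put $\operatorname{tr}\ell(M)=\log\det(I+M)-\operatorname{tr}M+\frac12\operatorname{tr}M^2$.

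Let $x$ solve $x=ce^{-\zeta x^2}$, and define
$$f_0=\frac{x-c}2+\frac{\zeta x^3}3,\qquad f_1=-\frac{(c-x)^2}4-\frac{\ell(\zeta x^2)}2+\frac{\zeta^4x^6}{24}.$$
For $\zeta c^2\ge18.6$ (note that $c_*^2=18.84\ldots$), let $(a,b)$ be the solution of
$$a=ce^{-\zeta(a^2+b^2)/2},\qquad b=ce^{-\zeta ab}$$
with the smallest $a$. Put $M=\frac\zeta2\begin{pmatrix}a^2&ab\\ b^2&ab\end{pmatrix}$ and
$$g_0=\frac{a+b-2c}4+\frac{\zeta(a^3+3ab^2)}{12},$$
$$g_1=\log2-\frac{(c-a)^2+(c-b)^2}8-\frac{\operatorname{tr}\ell(M)}2+\frac{\zeta^4(a^6+4a^3b^3+3a^2b^4)}{192}.$$

**Theorem 1.** There are smooth functions $f_2,f_3$ on $[0,\infty)\times[0,1]$ and $g_2,g_3$ on $\{\zeta c^2\ge18.6\}$ with the following property. Set
$$\Pi^{\rm dis}_n(c,s)=e^{f_0n^{3/2}+f_1n+f_2n^{1/2}+f_3},\qquad \Pi^{\rm ord}_n(c,s)=n^{-1/4}e^{g_0n^{3/2}+g_1n+g_2n^{1/2}+g_3},$$
with $\Pi_n^{\rm ord}=0$ if $\zeta c^2<18.6$. Then, for $p=c/\sqrt n$, uniformly over $s\in[0,1]$ and bounded $c$,
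$$\mathbb Es^X=(1+o(1))\big(\Pi^{\rm dis}_n+\Pi^{\rm ord}_n\big).$$
If also $\zeta c^2\le c_*^2-\delta$ for a fixed $\delta>0$, then $\log\mathbb Es^X$ has a uniform asymptotic expansion to all orders in $n^{-1/2}$, beginning with $\log\Pi_n^{\rm dis}$.

Let $\eta_0=0.01868\ldots$ be the value of $(x/c)^3$ at $c=c_*$, $s=0$.

**Theorem 2.** Fix $c>0$ and $\eta\in(0,1)$ with $c^2(1-\eta/\eta_0)<c_*^2$. Let $s\in(0,1)$ solve $s(x/c)^3=\eta$, and put
$$\sigma^2=\frac{sx^3}6+\frac{s^2x^5}{2(1+2\zeta x^2)}.$$
If $p\sim c/\sqrt n$ and $k\sim\eta\,\mathbb EX$ is an integer, then
$$\mathbb P(X=k)\sim\zeta\,\mathbb P(X\le k)\sim\frac1{\sqrt{2\pi\sigma^2n^{3/2}}}\ \min_{0<r\le1}r^{-k}\,\Pi_n^{\rm dis}(p\sqrt n,r).$$

Thus, in the main theorem of [1], the constants $1/e$ and $0.4993$ become $18.84$ and $0.0187$, and the error factor $\exp(o(n^{3/2}))$ becomes $1+o(1)$.

Let $\mathrm{MC}(G)$ be the fraction of the edges of $G$ in a maximum cut. Evaluating at $c=c_*$, $s=0$, put
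$$\mu=\partial_c(g_0-f_0)\approx0.117,\qquad d=(g_1-f_1)/\mu\approx8.40.$$

**Theorem 3.** Let $G$ be $G(n,p)$ conditioned on being triangle-free.

1. If $p=c_*/\sqrt n$, then $\mathrm{MC}(G)\ge0.99$ with high probability.
2. There is a sequence $p_n=c_*/\sqrt n-d/n+O(n^{-3/2})$ such that, for fixed $\tau\in\mathbb R$ and $p=p_n+\tau/n^2$,
$$\mathbb P(\mathrm{MC}(G)\ge0.99)\to\frac1{1+e^{-\mu\tau}}.$$
With high probability, either $\mathrm{MC}(G)\ge0.99$ or $\mathrm{MC}(G)=\frac12+o(1)$.

Part 1 proves the last assertion of [1, Conjecture 1] for $\eta=0$.

**Scope.** The functions $f_2,f_3,g_2,g_3$ come from a recursion of bounded depth followed by an integration. We do not give closed forms for them. Theorem 2 does not cover $0<\eta<\eta_0$ with $c$ large. We use two results from [4, 5], stated in Section 2. The second has a computer-assisted proof. Neither is needed in the range of [1].

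**Method.** We first prove an approximate fixed-point equation valid for all parameters. This combines Chen's Stein equation [12] with Chatterjee's approach to concentration [11]. We then solve a hierarchy of moment equations to all orders, in the spirit of loop equations for random matrices [13]. Conditioning on a vertex-deleted graph and integrating the edge density are ideas from [1]. Restricting the degrees inside the two parts follows [9].

## 2. Set-up

Write $\varepsilon=n^{-1/2}$. Graphs on $[n]$ are identified with their edge sets. We write $A$ for the adjacency matrix of $G$ and $D_{uv}$ for the codegree of $u$ and $v$. The graph $G-u$ is $G$ with the edges at $u$ deleted.

For $n\times n$ matrices, $Y\circ Y'=YY'/n$, and $\langle Y\rangle$ is the average entry. Products inside $\langle\cdot\rangle$ are entrywise. Diagonal entries of bounded matrices affect these operations by $O(1/n)$, and we ignore them in entrywise statements.

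A quantity is *negligible* if it is $O(\exp(-(\log n)^L))$ for every fixed $L$. An event holds *w.o.p.* (with overwhelming probability) if its complement has negligible probability. We write $F\prec\alpha$ or $F=O_\prec(\alpha)$ if, for every fixed $\delta>0$, $|F|\le n^\delta\alpha$ w.o.p. We fix $K\ge1$. All estimates are uniform over vertices, over $s$, and over activities at most $K$.

### 2.1. Three models

A model has one or two colour classes $V_i$, of sizes $\rho_in$. It has activities $z_e\in[0,K]$ that depend only on the colours of the ends of $e$, and a family $\mathcal D$ of graphs closed under taking subgraphs. A graph $G\in\mathcal D$ has probability proportional to
$$w(G)=s^{X(G)}\prod_{e\in G}\varepsilon z_e.$$
For $z\in[0,K]$ put $\kappa=\zeta z^2/2$ and $\theta=e^{-0.94\kappa}$. Let $\kappa_*=c_*^2/2=9.42\ldots$. We will often use
$$\kappa\theta\le0.0015,\qquad\kappa^2\theta\le1/64\qquad(\kappa\ge9.3).$$
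Call $G$ *sparse* if $\sqrt\zeta\,|G|\le0.8n^{3/2}$, and *dense* otherwise.

- The **free model** has one class, activity $z$ and no constraint. Its total weight is $Z$.
- The **sparse model** is the free model conditioned on being sparse. Its total weight is $Z_{\rm sp}$. Here $G$ is *slack* if $\sqrt\zeta\,|G|\le0.7n^{3/2}$.
- The **two-class model** has $\kappa\ge9.3$ and $\rho_{1,2}=\frac12\pm\gamma$ with $|\gamma|\le10^{-4}$. Cross pairs have activity $z$ and inner pairs have activity $z'\in[0,z]$. The family $\mathcal D(V_1,V_2)$ consists of the graphs whose inner degrees are all at most $\Delta=z\sqrt n/(200\kappa)$. Here $G$ is *slack* if they are all at most $\Delta/2$.

With $z=c/(1-c\varepsilon)$, the expectation in $G(n,p)$ is
$$\mathbb Es^X=(1-c\varepsilon)^{\binom n2}Z.\tag{1}$$

Put $R_{uv}=z_{uv}s^{D_{uv}}$ and $R_{uu}=0$. Given all other pairs, $e$ is present with probability at most $\varepsilon R_e\le\varepsilon z_e$. So $G$ is stochastically dominated by a graph with independent edges of probabilities $\varepsilon z_e$. In particular, w.o.p. all degrees are $O(\sqrt n)$, and $D_{uv}\prec1$.

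Comparing $w(G+e)$ with $w(G)$ gives the insertion identity
$$\mathbb E[A_eF(G)]=\varepsilon\,\mathbb E\big[(1-A_e)R_eF(G+e)\mathbf 1_{G+e\in\mathcal D}\big].\tag{2}$$
Call $e$ *unconstrained* if $G+e\in\mathcal D$ w.o.p. For such $e$, and $|F|\le\exp((\log n)^{O(1)})$, dropping the indicator causes a negligible error.

### 2.2. The fixed point

Let $T(Y)_{uv}=z_{uv}\exp(-\zeta(Y\circ Y)_{uv})$. With one class, let $x$ be the constant solution of $x=T(x)$. With two classes, $x$ is defined by the next lemma.

**Lemma 4.** In the two-class model, let $\mathcal C$ be the set of symmetric matrices with cross entries in $[0.97z,z]$ and inner entries in $[0,\theta z]$. Then $T$ maps $\mathcal C$ to itself. It contracts by a factor $\frac12$ in the norm $\max(\max_{\rm cross}|Y_e|,\,8\kappa\max_{\rm inner}|Y_e|)$. Its fixed point $x\in\mathcal C$ is constant on blocks and smooth in $(z,z',s,\gamma)$.

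*Proof.* For $Y\in\mathcal C$, the quantity $\zeta(Y\circ Y)_e$ is at most $2\kappa\theta$ on cross pairs. On inner pairs it is at least $2\kappa\cdot0.4999\cdot0.97^2>0.94\kappa$. Hence $T(\mathcal C)\subseteq\mathcal C$.

In a direction of norm $1$, the derivative of a cross entry of $T$ is at most $\frac14+2\kappa\theta<\frac12$ in absolute value. For an inner entry it is at most $4\kappa\theta$, and $8\kappa\cdot4\kappa\theta\le\frac12$. Finally, $T$ preserves block-constant matrices, and the implicit function theorem gives smoothness. ∎

When $z'=z$ and $\gamma=0$, the values of $x$ are the numbers $a,b$ of Section 1.2, with $z$ in place of $c$. Indeed, any solution with $a\le\theta z$ lies in $\mathcal C$.

We index $x$ by vertices or by their colours. Put $y=x\circ x$, and define matrices indexed by colours by
$$N_i=\operatorname{diag}(\rho_lx_{il})_l,\qquad M_i=\zeta N_ix.$$
Then
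$$I+M_i\ \text{ and }\ I-T'(x)\ \text{ are invertible},\tag{3}$$
where $T'(x)$ acts on symmetric block-constant matrices. With one class these are the numbers $1+\zeta x^2$ and $1+2\zeta x^2$. With two classes, use Lemma 4 and $\det(I+M_i)\ge1-(M_i)_{12}(M_i)_{21}\ge1-\kappa^2\theta$.

### 2.3. Quoted results

Write $t(H,\cdot)$ for homomorphism density. For a symmetric kernel $0\le Y\le z$, let
$$\mathcal B(Y)=\tfrac12\langle Y+Y\log(z/Y)\rangle-\tfrac\zeta6\,t(K_3,Y).$$

**(Q1)** [4, Corollary 1.2]. If $p\sqrt n\to c>0$ and $k/\mathbb EX\to\eta\in[0,1)$, then
$$n^{-3/2}\log\mathbb P(X\le k)\to-\frac c2\min_W\Big\{\langle W\log W-W+1\rangle+\frac{c^2}3\psi_\eta(t(K_3,W))\Big\}.$$
The minimum is over graphons. Here $\psi_\eta(t)=t-\eta+\eta\log(\eta/t)$ for $t>\eta$, and $\psi_\eta(t)=0$ otherwise.

Apply this with $\eta=s\,t(K_3,W)$ in the bound $\mathbb Es^X\ge s^k\mathbb P(X\le k)$, taking $k=0$ if $s\to0$. Whenever $(z,s)$ converges to a limit with $\kappa>0$, we get
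$$n^{-3/2}\log Z\ge\max\mathcal B-o(1).\tag{4}$$

**(Q2)** [4, 5]. For $\kappa>0$, the maximizers of $\mathcal B$, up to relabelling, are:

- the constant $x$, if $\kappa<\kappa_*$;
- the kernel with two equal blocks, value $a$ inside and $b$ across, if $\kappa>\kappa_*$;
- both of these, if $\kappa=\kappa_*$.

Indeed, a maximizer satisfies $Y=T(Y)$, so $W=Y/z$ has triangle density in $(0,1)$. Also, $W$ minimizes $\langle W\log W-W+1\rangle$ among graphons of at most that triangle density. By [5, Theorem 1.3], $W$ is constant or a symmetric two-block graphon. The remaining two-variable problem depends only on $\kappa$, and is solved in [4, Theorem 1.6 and the discussion following it].

## 3. An approximate fixed-point equation

In the next two lemmas, $u$ is a vertex and $W\not\ni u$ is a fixed vertex set such that all pairs $uw$ with $w\in W$ are unconstrained.

**Lemma 5.** Let $F$ and $B_w$ ($w\in W$) be functions of $G$ bounded by a fixed power of $n$. Suppose that $B_w(G+uw)\prec1$ and $F(G+uw)-F(G)\prec\varepsilon$ for $w\in W$, and that
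$$F(G)=\frac1n\sum_{w\in W}\big[\varepsilon^{-1}A_{uw}B_w(G)-(1-A_{uw})R_{uw}B_w(G+uw)\big]+O_\prec(\varepsilon).$$
Then $F\prec\varepsilon^{1/2}$.

*Proof.* Fix $L$ and a small $\delta>0$. Let $k=2\lceil(\log n)^L\rceil$ and $\phi=\|F\|_k$. Multiply the display by $F^{k-1}$, take expectations and use (2). Up to a negligible error, the term indexed by $w$ becomes
$$\mathbb E\big[(1-A_{uw})R_{uw}B_w(G+uw)\big(F(G+uw)^{k-1}-F(G)^{k-1}\big)\big].$$
By the mean value theorem and Hölder's inequality,
$$\phi^k\le Kkn^{2\delta}\varepsilon(\phi+n^\delta\varepsilon)^{k-2}+n^\delta\varepsilon\phi^{k-1}+\text{negligible}.$$
If $\phi\ge\varepsilon^{1/2}$, the last two terms are $o(\phi^k)$, and $(\phi+n^\delta\varepsilon)^{k-2}\le2\phi^{k-2}$. So in every case $\phi^2=O(kn^{2\delta}\varepsilon)$. Markov's inequality gives $\mathbb P(|F|>n^{2\delta}\varepsilon^{1/2})\le e^{-k}$. ∎

A bounded vector $\omega=\omega(G)$ is *stable at $u$* if $\omega_v(G+uw)-\omega_v(G)\prec\varepsilon$ for all $v,w$. For example, any bounded function of $G-u$ is stable at $u$. Put
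$$D^W_{uv}=\sum_{w\in W}A_{uw}A_{wv},\qquad\Lambda^W_{uv}=\varepsilon\sum_{w\in W}R_{uw}A_{wv}.$$

For $r\in[0,1]$ and $\Lambda\ge0$, define $\varphi_\Lambda(0)=0$ and $\varphi_\Lambda(k)=-\int_r^1t^{k-1}e^{-\Lambda(t-r)}dt$ for $k\ge1$. Then $|\varphi_\Lambda|\le1$ and $|\partial_\Lambda\varphi_\Lambda|\le1$. Integration by parts gives
$$k\varphi_\Lambda(k)-\Lambda\varphi_\Lambda(k+1)=r^k-e^{-(1-r)\Lambda}\qquad(k\ge0).\tag{5}$$

**Lemma 6.** If $\omega$ is stable at $u$ and $r\in[0,1]$, then
$$\frac1n\sum_{w\in W}\omega_w(\varepsilon^{-1}A_{uw}-R_{uw})\prec\varepsilon^{1/2},\tag{6}$$
$$\frac1n\sum_{v\ne u}\omega_v\big(r^{D^W_{uv}}-e^{-(1-r)\Lambda^W_{uv}}\big)\prec\varepsilon^{1/2}.\tag{7}$$

*Proof.* Adding $uw$ changes $R_{uv}$ and $D^W_{uv}$ only for $v\in N(w)$. For $v\ne w$, it changes $\Lambda^W_{uv}$ by at most $K\varepsilon D_{vw}\prec\varepsilon$. So both left sides have increments $O_\prec(\varepsilon)$.

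For (6), apply Lemma 5 with $B_w=\omega_w$. For (7), take
$$B_w=\varepsilon\sum_{v\ne u}\omega_vA_{wv}\,\varphi_{\Lambda^W_{uv}}(D^W_{uv}).$$
Exchange the sums over $v$ and $w$, and abbreviate $D=D^W_{uv}$ and $\Lambda=\Lambda^W_{uv}$. The expression in Lemma 5 becomes
$$\frac1n\sum_{v\ne u}\omega_v\big[D\varphi_\Lambda(D)-\Lambda\varphi_\Lambda(D+1)\big]+O_\prec(\varepsilon).$$
Now use (5). ∎

Suppose that $v\notin W$ and that the pairs $vw$, $w\in W$, are also unconstrained. If $uv\notin G$, then $R_{uw}(G)=R_{uw}(G-v)$ for $w\ne v$. So (6), applied at $v$, gives
$$(1-A_{uv})\Big(\Lambda^W_{uv}-\frac1n\sum_{w\in W}R_{uw}R_{vw}\Big)\prec\varepsilon^{1/2}.\tag{8}$$

Define
$$\Lambda_{uv}=\varepsilon\sum_wR_{uw}A_{wv},\qquad P=R\circ R,\qquad Q_{uv}=z_{uv}e^{-\zeta P_{uv}}.$$
W.o.p., adding an edge changes $O(\sqrt n)$ entries in each row of $R$, and so changes each entry of $P$ by $O(\varepsilon)$. Thus vectors of Lipschitz functions of entries of $P$ are stable at every vertex.

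**Proposition 7.** Suppose all pairs are unconstrained. For $u\ne v$, $r\in[0,1]$ and $\omega$ stable at $u$, each of the following is $O_\prec(\varepsilon^{1/2})$:

- (a) $(1-A_{uv})(\Lambda_{uv}-P_{uv})$;
- (b) $\frac1n\sum_{w\neq u}\omega_w(r^{D_{uw}}-e^{-(1-r)P_{uw}})$;
- (c) $\frac1n\sum_w\omega_w(R_{uw}-Q_{uw})$ and $\frac1n\sum_w\omega_w(\varepsilon^{-1}A_{uw}-Q_{uw})$;
- (d) $P_{uv}-(Q\circ Q)_{uv}$ and $Q_{uv}-T(Q)_{uv}$.

*Proof.* Part (a) is (8). Part (b) follows from (7) and (a), because the neighbours of $u$ contribute $O(\varepsilon)$. Part (c) follows from (b) with $r=s$, together with (6).

For (d), row $v$ of $R(G)$ differs from row $v$ of $R(G-u)$ in $O(\sqrt n)$ entries. So (c) at $u$ lets us replace $(R\circ R)_{uv}$ by $(Q\circ R)_{uv}$. Then (c) at $v$, with the stable vector $Q_{u\cdot}$, replaces this by $(Q\circ Q)_{uv}$. ∎

## 4. The two phases

Call a sparse or two-class model *regular*, on a set of parameters, if w.o.p. $G$ is slack and
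$$|\Lambda_{uv}-y_{uv}|\le\varepsilon^{1/3}\quad\text{for all non-edges }uv.\tag{9}$$

**Lemma 8.** The two-class model is regular. W.o.p. all its cross degrees are at least $0.48z\sqrt n$.

*Proof.* Cross pairs are unconstrained. Let $u,v\in V_1$ and $W=V_2$. By domination, w.o.p. all cross degrees are at most $0.501z\sqrt n$. Hence
$$\zeta\sum_{w\in W}D_{uw}\le2\zeta\Delta\cdot0.501z\sqrt n=0.01002n.$$
Since $s^k\ge1-\zeta k$, it follows that
$$\frac1n\sum_{w\in W}R_{uw}R_{vw}\ge0.479z^2.\tag{10}$$
By (7), (8) and (10), w.o.p.
$$\frac1n\sum_{v\in V_1\setminus\{u\}}s^{D^W_{uv}}\le0.6\theta.\tag{11}$$

Given the cross edges, the inner edges at $u$ are dominated by independent variables with means $\varepsilon zs^{D^W_{uv}}$. Under (11), the total mean is at most $120\kappa\theta\Delta\le0.18\Delta$. The same holds for $V_2$. By Chernoff's bound, $G$ is slack w.o.p., so Proposition 7 applies.

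By (10), inner entries of $Q$ are at most $\theta z$. By (11), cross entries of $P$ are at most $1.2\theta z^2$. So $Q\in\mathcal C$. Lemma 4 and Proposition 7(d) now give $Q_{uv}-x_{uv}\prec\varepsilon^{1/2}$. Parts (a) and (d) give (9), and part (c) gives the degree bound. ∎

**Lemma 9.** In the free model, suppose $(z,s)$ converges to a limit with $\kappa>0$. Then, for every fixed $\delta>0$, w.o.p. $\mathcal B(Q)\ge\max\mathcal B-\delta$.

*Proof.* We expose the pairs in random order, as in [3, 14]. Fix a bounded nonnegative symmetric matrix $\tilde P$. Give the pairs independent uniform times $\tau_e\in[0,1]$. In time order, include $e$ with probability
$$\varepsilon z\,e^{-\zeta(1-\tau_e^2)\tilde P_e}s^{k_e},$$
where $k_e$ is the number of triangles that $e$ would close. Let $\nu_\tau$ be the law of the resulting graph. By Jensen's inequality, $\sum_G\exp(\mathbb E_\tau\log\nu_\tau(G))\le1$.

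Fix $G$ with $w(G)>0$. Then $\sum_{e\in G}k_e=X(G)$. Given $\tau_e$, the variable $k_e$ is $\mathrm{Bin}(D_e,\tau_e^2)$. Therefore
$$\log w(G)\le\mathbb E_\tau\log\nu_\tau(G)+\frac{2\zeta}3\sum_{e\in G}\tilde P_e+\varepsilon z\sum_e\int_0^1e^{-\zeta(1-t^2)\tilde P_e}(1-\zeta t^2)^{D_e}dt+O(n).$$

Sample $\lceil\log^2n\rceil$ columns of $R$ and apply Hoeffding's inequality. This shows that $P=R\circ R$ is entrywise within $o(1)$ of the normalized Gram matrix of some such sample. The entries of $R$ take at most $n+1$ values. So these Gram matrices lie in a fixed family of size $\exp(o(n^{3/2}))$. Choose $\tilde P$ from this family.

By Proposition 7(b) on a fine grid of values of $r$, and by (c) and (d), w.o.p. the two sums above total
$$n^{3/2}\big(\tfrac\zeta3\langle QP\rangle+\tfrac12\langle Q\rangle+o(1)\big)=n^{3/2}(\mathcal B(Q)+o(1)).$$
Sum over $G$ and $\tilde P$. The graphs satisfying this estimate and $\mathcal B(Q)<\max\mathcal B-\delta$ have total weight at most $\exp(n^{3/2}(\max\mathcal B-\delta+o(1)))$. Compare with (4). ∎

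**Proposition 10.** Fix $\delta>0$. In the free model, w.o.p. one of the following holds.

- **(I)** $\kappa\le\kappa_*+\delta$, $\sqrt\zeta\,|G|\le0.7n^{3/2}$, and (9) holds for the constant $x$.
- **(II)** $\kappa\ge\kappa_*-\delta$, $G$ is dense, and $G\in\mathcal D(V_1,V_2)$ for some partition with $|\gamma|\le\delta$.

*Proof.* Passing to subsequences, we may assume that $(z,s)$ converges.

Suppose first that $\lim\kappa<1/5$. On matrices with entries in $[0,z]$, the map $T$ has Lipschitz constant at most $4\kappa<4/5$ in the maximum norm. So $Q_{uv}-x\prec\varepsilon^{1/2}$, and Proposition 7 gives (I).

Otherwise, Lemma 9 applies. Graphon space is compact and $\mathcal B$ is upper semicontinuous in the cut metric [15]. So w.o.p. $Q$ is within $o(1)$ in cut norm of a matrix $x$ representing one of the maximizers in (Q2). For *every* vertex $u$,
$$\frac1n\sum_v\big|(Q\circ Q)_{uv}-(Q\circ x)_{uv}\big|\le2z\|Q-x\|_\square=o(1).$$
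By Proposition 7(d), row $u$ of $Q$ is therefore $o(1)$-close, in normalized $\ell^1$, to $h^u=z\exp(-\zeta(Q\circ x)_{u\cdot})$. This vector is constant on the blocks of $x$, and it solves
$$h=z\exp(-\zeta\,h\circ x)\tag{12}$$
up to $o(1)$. By compactness it is within $o(1)$ of an exact solution.

**The constant case.** The only solution of (12) is $h=x$. So $Q\circ Q=x^2+o(1)$ entrywise, and hence $\phi:=\max|Q_{uv}-x|=o(1)$. Let $e_u$ be the mean of row $u$ of $Q-x$. Linearizing Proposition 7(d) gives
$$Q_{uv}-x=-\zeta x^2(e_u+e_v)+O(\phi^2)+O_\prec(\varepsilon^{1/2}).$$
Average first over both indices, and then over one. This gives $e_u=O(\phi^2)+O_\prec(\varepsilon^{1/2})$, and hence the same bound for $\phi$. So $\phi\prec\varepsilon^{1/2}$ in this case, and (9) follows. Also $|G|=(x/2+o(1))n^{3/2}$, and $\sqrt\zeta\,x<1.2$ for $\kappa\le9.5$. Thus (I) holds.

**The two-block case.** Here $\lim\kappa\ge\kappa_*$. Put $\bar a=a/z\le\theta$ and $\bar b=b/z\ge0.997$. With $h=z(\alpha,\beta)$, equation (12) reads
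$$\log\alpha=-\kappa(\bar a\alpha+\bar b\beta),\qquad\log\beta=-\kappa(\bar b\alpha+\bar a\beta).$$
There is one symmetric solution $\alpha=\beta=\alpha_0$. It satisfies $\alpha_0>\theta$, since otherwise $\alpha_0\ge e^{-2\kappa\theta}$. It satisfies $\alpha_0<0.184$, since $\kappa\bar b\ge9.27$ and $e^{-9.27\cdot0.184}<0.184$.

Now suppose $\beta/\alpha=e^{2t}$ with $t>0$. Subtracting the equations gives $\beta-\alpha=2t/(\kappa(\bar b-\bar a))$. Adding them then gives
$$\log\frac t{\sinh t}+\frac{\bar b+\bar a}{\bar b-\bar a}\,t\coth t=\log(\kappa(\bar b-\bar a)).$$
The left side has derivative at least $1/t-t/\sinh^2t>0$. So the solutions of (12) are exactly $(a,b)$, $(b,a)$ and $z(\alpha_0,\alpha_0)$.

Let $U_1,U_2,U_0$ be the sets of vertices $u$ for which $h^u$ is close to these three solutions, respectively. Since $\|Q-x\|_\square=o(1)$ and $a<z\alpha_0<b$, the sets $U_1,U_2$ agree with the two blocks up to $o(n)$ vertices. By Proposition 7(d) and (12),
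$$Q_{uv}=h^u_i+o(1)\qquad\text{for all }u\text{ and all }v\in U_i\setminus\{u\},\ i=1,2.$$
In particular, for $v_0\in U_1$, the indicator of $U_i$ equals $\chi_i(Q_{v_0\,\cdot})$ away from $v_0$, for a fixed Lipschitz function $\chi_i$. Such vectors are stable. Proposition 7(c) and a union bound over $v_0$ give
$$|N(u)\cap U_i|=(h^u_i/2+o(1))\sqrt n\qquad\text{for all }u.\tag{13}$$

It remains to show that $U_0$ is empty. A vertex $u\in U_0$ has degree at most $0.185z\sqrt n$. By (13), $G-u$ has a set $S\not\ni u$ with $|S|\ge0.4995n$ that spans $e(S)\le\theta zn^{3/2}/7$ edges.

Condition on any value of $G-u$ that has such a set. A possible neighbourhood $Y$ of $u$ has weight $(\varepsilon z)^{|Y|}s^{e(Y)}$. By Harris's inequality, the subsets of $S$ have total weight at least
$$(1+\varepsilon z)^{|S|}(1-\zeta\varepsilon^2z^2)^{e(S)}\ge e^{0.499z\sqrt n}.$$
The sets of size at most $0.185z\sqrt n$ have total weight at most $(e/0.185)^{0.185z\sqrt n}\le e^{0.498z\sqrt n}$. So the probability that this case occurs with $U_0\neq\emptyset$ is negligible.

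By (13), the partition $(U_1,U_2)$ has inner degrees at most $(\theta z/2+o(1))\sqrt n<\Delta$. Finally, $\sqrt\zeta\,|G|\ge0.24\sqrt{2\kappa}\,n^{3/2}>n^{3/2}$. Thus (II) holds. ∎

Conditioning on an event of probability at least $1/n$ preserves overwhelming probability. So **the sparse model is regular on the set of parameters with $Z_{\rm sp}\ge Z/n$.**

The ratio $Z_{\rm sp}/Z$ is nonincreasing in $z$, because its derivative in $\log z$ is the covariance of $|G|$ with a nonincreasing function of $|G|$. So if $Z_{\rm sp}\ge Z/n$ holds at $z$, it holds on $[0,z]$.

## 5. Decay of centred moments

In Sections 5 and 6 the model is regular. Put
$$\xi_e=\varepsilon^{-1}A_e-x_e,\qquad\xi_H=\prod_{e\in H}\xi_e,\qquad m(H)=\mathbb E\xi_H.$$
Graphs $H$ have no isolated vertices. By symmetry, $m(H)$ depends only on the coloured isomorphism type of $H$. Set $m(H)=0$ for types that do not fit in $[n]$.

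By domination, $\mathbb E|\xi_H|\le(2K)^{|H|}$. Hence estimates with error $O(C^{|H|}\varepsilon^j)$, for fixed $j$, are trivial when $|H|>\log n$ and $C$ is large. When $|H|\le\log n$, negligible events can be ignored in such estimates.

A set $U\subseteq V(H)$ is *scattered* if any two of its vertices are non-adjacent and have at most one common neighbour in $H$.

**Lemma 11.** For each $j\ge1$ there is $C$ such that $|m(H)|\le C^{|H|}\varepsilon^j$ for every triangle-free $H$ with a scattered set of size $6j$.

*Proof.* Assume $|H|\le\log n$. Let $\mathcal P$ be the set of pairs inside $V(H)$ that are not in $H$. By domination, the event $|G\cap\mathcal P|\ge j$ contributes at most $|\mathcal P|^j(K\varepsilon)^j(2K)^{|H|}$. So it suffices to bound the contribution of the event $G\cap\mathcal P=F$, for a fixed $F$ with $|F|<j$.

Remove from the scattered set the ends of the edges of $F$, and the vertices whose $H$-neighbourhood contains an edge of $F$. Each edge of $F$ removes at most three vertices. Let $U$ consist of $3j$ of the remaining vertices.

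Split the event $G\cap\mathcal P=F$ into *atoms* according to the edges of $G$ that do not meet $U$. Let $\mathcal G$ be the event that $G$ is slack, satisfies (9), and has all codegrees at most $n^{1/10}$. By Markov's inequality, the atoms with $\mathbb P(\mathcal G^c\mid\text{atom})>e^{-\log^3n}$ have negligible total probability. Condition on any other atom.

In this atom $U$ spans no edge, and the fixed part of $G$ is slack. So the weight and the constraint both factor over $u\in U$. The neighbourhoods $N(u)$, $u\in U$, are therefore independent.

Fix $u\in U$. For $S\subseteq N_H(u)$, put $r(S)=\varepsilon^{-|S|}\mathbb P(S\subseteq N(u))\le K^{|S|}$. Take $v\in S$ and let $\mathbf I=(1-A_{uv})\mathbf 1[S\setminus\{v\}\subseteq N(u)]$. Identity (2) holds within the atom for the pair $uv$ and for all pairs $uw$ with $w\notin V(H)$. Also, all common neighbours of $u$ and $v$ lie outside $V(H)$, because $H$ is triangle-free and by the choice of $U$.

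Let $\varphi=\varphi_{y_{uv}}$ be the function in (5) with $r=s$. Up to errors $O(ne^{-\log^3n})$, identity (2) gives
$$\mathbb P(S\subseteq N(u))=\varepsilon z_{uv}\,\mathbb E[\mathbf I\,s^{D_{uv}}],\qquad\mathbb E[\mathbf I\,D_{uv}\varphi(D_{uv})]=\mathbb E[\mathbf I\,\Lambda'\varphi(D_{uv}+1)],$$
where $\Lambda'=\varepsilon\sum_{w\notin V(H)}(1-A_{uw})R_{uw}A_{wv}$. On $\mathcal G\cap\{\mathbf I=1\}$ we have $\Lambda'=y_{uv}+O(\varepsilon^{1/3})$. By (5) and $z_{uv}e^{-\zeta y_{uv}}=x_{uv}$,
$$r(S)=x_{uv}\,r(S\setminus\{v\})+O(K^{|S|}\varepsilon^{1/3}).$$
By induction, $r(S)=\prod_{v\in S}x_{uv}+O(|S|K^{|S|}\varepsilon^{1/3})$. Since $N_H(u)$ is nonempty, the main terms cancel on expanding the product, and
$$\mathbb E\prod_{v\in N_H(u)}\xi_{uv}=O\big(C^{|N_H(u)|}\varepsilon^{1/3}\big).$$

Multiply over the $3j$ vertices of $U$. The other factors of $\xi_H$ are constant on the atom, and their product has unconditional $L^1$ norm at most $(2K)^{|H|}$. Summing over atoms proves the lemma. ∎

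## 6. The expansion to all orders

### 6.1. The moment equations

Fix $J\ge1$ and let $e=uv\in H$. Given the other pairs, $e$ is present with probability $\varepsilon R_e/(1+\varepsilon R_e)$, provided $G+e\in\mathcal D$. Hence
$$m(H)=\mathbb E\Big[\Big(\sum_{i=1}^J(-\varepsilon)^{i-1}R_e^i-x_e\Big)\xi_{H-e}\Big]+O(C^{|H|}\varepsilon^J).\tag{14}$$
Substitute $R_e^i=z_e^i\prod_{w\ne u,v}(1-(1-s^i)A_{uw}A_{vw})$ and expand. Rewrite the result using
$$A_f=\varepsilon(x_f+\xi_f)\quad(f\notin H),\qquad A_f\xi_f=(1-\varepsilon x_f)(x_f+\xi_f)\quad(f\in H).$$

Each vertex $w\notin V(H)$ that is used carries a factor $\varepsilon^2$. Suppose $H$ has $v_l$ vertices of colour $l$. By symmetry, the choice of $k$ outside vertices of that colour contributes
$$\varepsilon^{2k}\binom{\rho_ln-v_l}k=\frac1{k!}\prod_{i<k}\big(\rho_l-(v_l+i)\varepsilon^2\big).$$
Truncating this polynomial in $\varepsilon$ below degree $J$ causes an error $O((v_l+k+1)^{O(J)}\varepsilon^J/k!)$. We obtain
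$$m(H)=\sum_{j<J}\varepsilon^j\sum_{H'}a_j(H,e;H')\,m(H')+O(C^{|H|}\varepsilon^J).\tag{15}$$
The coefficients do not depend on $n$ and are smooth in the parameters. Call a term of (15) a *move* from $H$ to $H'$ of *cost* $j$. The construction has three properties.

**(M1)** For each $B\ge1$ there is $C$ with $\sum_{H'}|a_j|B^{|H'|}\le C^{|H|}$. The same holds for any fixed derivative in the parameters. This follows from the factors $1/k!$.

**(M2)** A move of cost $j$ deletes $e$ and possibly other edges. It adds at most $j$ edges between old vertices, none of them $e$. It may add new vertices, whose neighbourhoods are nonempty subsets of $\{u,v\}$.

**(M3)** If $H$ is triangle-free, each use of a vertex $w\in V(H)$ carries a factor $\varepsilon$. Since $z_ee^{-\zeta y_e}=x_e$, the moves of cost zero are then the terms of
$$x_e\,\xi_{H-e}\Big[\exp\Big(-\zeta\sum_w\rho_w(x_{vw}\xi_{uw}+x_{uw}\xi_{vw}+\xi_{uw}\xi_{vw})\Big)-1\Big].$$
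Here the sum is over the colour of a new vertex $w$, and each factor in the exponential series uses a different new vertex. These moves delete only $e$, add at least one new vertex, and keep the graph triangle-free.

Call a move in (M3) *trivial* if it replaces an end of $e$ that is a leaf of $H$ by a single new leaf. Such a move only recolours that leaf. Move the trivial terms to the left side of (15), and consider all colourings of the leaf ends of $e$ together.

If exactly one end is a leaf and the other has colour $i$, the resulting linear system has matrix $(\delta_{lk}+\zeta x_{il}x_{lk}\rho_k)_{l,k}$, which is similar to $I+M_i$. If both ends are leaves, its operator is $I-T'(x)$. By (3) we can solve these systems.

So we may assume that (15) has **no trivial moves**. Property (M1) and the descriptions of the moves remain valid, up to recolouring.

### 6.2. Termination

**Lemma 12.** Any $18J$ consecutive nontrivial moves of cost zero, starting from a triangle-free graph, produce a graph with a scattered set of size $6J$.

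*Proof.* Ignore colours. A nontrivial move that isolates an end $v$ of $e=uv$ adds $k\ge2$ leaves at $u$. Regard it instead as keeping $e$ and adding $k-1$ leaves. With this convention no vertex disappears, each move creates a vertex, and no edge is added between existing vertices.

Choose one new vertex from each move. Call its neighbours at the time of its creation its *parents*. There are at most two, so the parent relation on the chosen vertices is 3-colourable. Take $6J$ chosen vertices, none a parent of another.

Let $w,w'$ be two of them, with $w'$ the later. They are never adjacent. So no later vertex is joined to both, and all their common neighbours are parents of $w'$. If there were two, these would have formed a triangle with $w$ just before $w'$ was created. ∎

**Proposition 13.** For every fixed nonempty triangle-free $H$ and every $J$,
$$m(H)=\sum_{j=1}^{J-1}m_j(H)\varepsilon^j+O(\varepsilon^J),$$
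where the $m_j(H)$ are smooth functions of the parameters.

*Proof.* Let $\tau(H')$ be the least number of edges whose deletion makes $H'$ triangle-free. Iterate (15). If $\tau(H')>0$, choose $e$ in a minimum such set. Otherwise choose any edge. By (M2), a move of cost $j$ changes $\tau$ to at most $\max(\tau-1,0)+j$.

Stop a branch of the iteration as soon as one of the following occurs:

1. the graph is empty, so its moment is $1$;
2. the total cost is at least $J$;
3. the graph is triangle-free and has a scattered set of size $6J$.

On a branch of total cost less than $J$, fewer than $J$ moves have positive cost, and fewer than $J$ start from a graph containing a triangle. By Lemma 12, every branch stops within $(2J+1)(18J+1)$ moves.

By (M1), applied boundedly many times, all sums converge absolutely and uniformly, as do their derivatives in the parameters. The errors in (15) and the branches of the second kind contribute $O(\varepsilon^J)$. So do the branches of the third kind, by Lemma 11. The branches of the first kind give the polynomial. Its constant term is zero by (M3). ∎

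With one class, this construction defines $m_j$ for all $z\ge0$ and $s\in[0,1]$, whether or not the model is regular.

**Corollary 14.** Let $\mathcal Z$ be the total weight of the two-class model, or of the sparse model with $Z_{\rm sp}\ge Z/n$. For every $J$,
$$n^{-3/2}\log\mathcal Z=\sum_{j<J}\Phi_j\varepsilon^j+O(\varepsilon^J),$$
where the $\Phi_j$ are smooth.

*Proof.* We have $\partial\log\mathcal Z/\partial\log z_e=\mathbb EA_e=\varepsilon(x_e+m(e))$. In the sparse model, integrate from $z=0$, where $\mathcal Z=1$. In the two-class model, integrate from $z'=0$, where $\log\mathcal Z=\rho_1\rho_2n^2\log(1+\varepsilon z)$. The model is regular along the path.

At $z_e=0$ we have $\xi_e\equiv0$ for every $n$, so the $m_j(e)$ vanish there. Thus $m_j(e)/z_e$ is smooth, as is $x_e/z_e$. Apply Proposition 13 with $J+1$. The range $z_e\le\varepsilon^{J+1}$ contributes $O(\varepsilon^{J+1})$, because $\mathbb EA_e\le\varepsilon z_e$. The error on the rest of the path is $O(\varepsilon^{J+1}\log n)$. ∎

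## 7. The first two coefficients

**Proposition 15.** We have $\Phi_0=\mathcal B(x)$, with $z_e$ in place of $z$ in the definition of $\mathcal B$. Also $\Phi_1=\Omega(x)$, where
$$\Omega(x)=-\frac14\sum_{i,j}\rho_i\rho_jx_{ij}^2-\frac12\sum_i\rho_i\operatorname{tr}\ell(M_i)+\frac{\zeta^4}{24}t(K_4,x).$$

*Proof.* Both formulas hold at the start of the integration path. (With two classes, $M_i$ is nilpotent there.) Since $x$ is a critical point of $\mathcal B$, along the path
$$d\mathcal B=\tfrac12\sum\rho_i\rho_jx_{ij}\,d\log z_{ij}=d\Phi_0.$$
For $\Phi_1$ we need $m_1(e)$. We find it by exhibiting a first-order solution of the moment equations.

**The candidate.** Define symmetric matrices $\Gamma^i=-\zeta x(I+M_i)^{-1}$ and $\beta^i=\Gamma^i+\zeta x$. For a pair $uv$, put $\nu_w=-\zeta\rho_wx_{uw}x_{vw}$, where $w$ ranges over colours. Then $\sum_w\nu_w=-\zeta y_{uv}$. Since $\beta^u=-\Gamma^uM_u$,
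$$\beta^u_{kv}=\sum_w\nu_w\Gamma^u_{kw}.\tag{16}$$
Let $(\mathcal L\alpha)_{uv}=\alpha_{uv}-\sum_w\nu_w(\alpha_{uw}+\alpha_{vw})$. By the identity $\det(I+BC)=\det(I+CB)$, the operator $\mathcal L$ has the same determinant as $I-T'(x)$. So we may define $\alpha$ by
$$(\mathcal L\alpha)_{uv}=S_{uv}:=-x_{uv}+\sum_w\nu_w\beta^w_{uv}+\frac12\sum_{w,w'}\nu_w\nu_{w'}(\Gamma^u+\Gamma^v+\zeta^2x)_{ww'}.\tag{17}$$

For triangle-free $H$, put
$$\Theta(H)=\sum_{e\in H}\alpha_e+\sum_u\sum_{\{k,l\}\subseteq N_H(u)}\beta^u_{kl}+\sum_{\text{pairs }f}x_f\big(s^{D_f(H)}-1\big).$$
Put $\Theta(H)=0$ otherwise. Write $x^H=\prod_{e\in H}x_e$ and $\bar A^H=\prod_{e\in H}\varepsilon^{-1}A_e$. Define a linear functional on functions of $G$ by
$$\tilde{\mathbb E}\bar A^H=x^Hs^{X(H)}(1+\varepsilon\Theta(H)).$$

We claim that, for $e=uv\in H$,
$$\tilde{\mathbb E}\big[(\varepsilon^{-1}A_e-R_e+\varepsilon R_e^2)\bar A^{H-e}\big]=\begin{cases}O(C^{|H|}\varepsilon^2)&\text{if $H$ is triangle-free,}\\ O(C^{|H|}\varepsilon)&\text{in general.}\end{cases}\tag{18}$$

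**Proof of (18).** Expand $R_e=z_e\sum_Y(-\zeta)^{|Y|}\prod_{w\in Y}A_{uw}A_{vw}$ over vertex sets $Y$. At order zero, the common neighbours of $u,v$ in $H$ give a factor $s^{D_e(H)}$, and the outside vertices give $e^{-\zeta y_e}$. This proves the second case.

Now let $H$ be triangle-free. We compare coefficients of $\varepsilon x^H$. The term $\varepsilon R_e^2$ gives $x_ee^{\zeta^2y_e}$.

The sets $Y$ meeting $V(H)$ contribute at this order only if they meet it in a single $H$-neighbour $k$ of $u$ or $v$. For $k\in N_H(u)\setminus\{v\}$, the contribution to $\tilde{\mathbb E}[R_e\bar A^{H-e}]$ is $-\zeta x_{kv}s^{D_{kv}(H-e)}$, and symmetrically for $v$. These terms add up to the change in the third sum of $\Theta$ from $H-e$ to $H$.

For $Y$ outside $V(H)$, let $H_Y$ be $H-e$ with each vertex of $Y$ joined to $u$ and $v$. Below, $k$ ranges over $N_H(u)\setminus\{v\}$ and $l$ over $N_H(v)\setminus\{u\}$. Using $s^2-1=\zeta^2-2\zeta$,
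$$\begin{aligned}\Theta(H_Y)-\Theta(H-e)={}&\sum_{w\in Y}\Big(\alpha_{uw}+\alpha_{vw}+\beta^w_{uv}+\sum_k\Gamma^u_{kw}+\sum_l\Gamma^v_{lw}\Big)\\&+\sum_{\{w,w'\}\subseteq Y}(\Gamma^u+\Gamma^v+\zeta^2x)_{ww'}+x_e(s^{|Y|}-1).\end{aligned}$$
This is averaged over the colour sequences of $Y$ with signed weights $e^{\zeta y_e}\prod_{w\in Y}\nu_w/|Y|!$, which sum to $1$. Under this average, single sums become $\sum\nu_w$, pair sums become $\frac12\sum\nu_w\nu_{w'}$, and $s^{|Y|}$ becomes $e^{\zeta^2y_e}$. By (16) and (17), the average equals
$$\alpha_{uv}+\sum_k\beta^u_{kv}+\sum_l\beta^v_{lu}+x_ee^{\zeta^2y_e}.$$
The first three terms are the change in the first two sums of $\Theta$ from $H-e$ to $H$. The last cancels the contribution of $\varepsilon R_e^2$. This proves (18).

**Identification of $m_1$.** Put $\tilde m(H)=\tilde{\mathbb E}\xi_H$, so $|\tilde m(H)|\le C^{|H|}$. We have $s^D-1=\sum_{k\ge1}(-\zeta)^k\binom Dk$. So on triangle-free graphs, $\Theta$ is a combination of counts of coloured copies of $K_2$ and $K_{2,k}$. By inclusion–exclusion, $\tilde m$ vanishes on every other nonempty triangle-free graph. In particular it vanishes on those with a scattered set of size at least $3$.

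Passing from (14) to (15) used only linearity, symmetry and an exponential bound on the moments. So, by (18), $\tilde m$ satisfies (15) with the errors in (18). A graph containing a triangle is reached only at cost at least $1$. The iteration in Proposition 13 therefore gives $\tilde m(e)=\varepsilon m_1(e)+O(\varepsilon^2)$. Hence $m_1(e)=x_e\alpha_e$.

**Integration.** Use $d\operatorname{tr}\ell(M)=\operatorname{tr}(M^2(I+M)^{-1}dM)$ and $dM_i=\zeta N_i\,dx+\zeta\,dN_i\,x$. These give
$$d\Omega=\tfrac12\sum_{i,j}\rho_i\rho_jS_{ij}\,dx_{ij}.$$
The two parts of $dM_i$ produce the $\beta$ term and the $\Gamma$ terms of (17), respectively. The first and last terms of $\Omega$ produce the terms $-x$ and $\zeta^2x$.

The fixed-point equation gives $d\log z=\mathcal L(d\log x)$. The operator $\mathcal L$ is self-adjoint for the weights $\rho_i\rho_jx_{ij}$. Therefore
$$d\Phi_1=\tfrac12\sum\rho_i\rho_jx_{ij}\alpha_{ij}\,d\log z_{ij}=\tfrac12\sum\rho_i\rho_jS_{ij}\,dx_{ij}=d\Omega.\qquad∎$$

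## 8. Proofs of the main theorems

### Proof of Theorem 1

**The dense graphs.** Let $\kappa\ge9.3$ and $z'=z$. Let $Z(V_1,V_2)$ be the total weight of the two-class model. We first show that, w.o.p. in this model, $G$ belongs to $\mathcal D(V_1',V_2')$ for no other unordered partition.

Suppose it does. Let $Y$ be the set of vertices that change sides, with the sides labelled so that $0<|Y|\le n/2$. Cross edges leaving $Y$ become inner edges. So, by Lemma 8, $Y$ spans at least
$$\tfrac12(0.48z\sqrt n-\Delta)|Y|\ge0.23z\sqrt n\,|Y|$$
cross edges. But by domination and the matrix Bernstein inequality [16], w.o.p. every such $Y$ spans at most
$$\varepsilon z|Y|^2/4+n^{1/3}|Y|\le(z\sqrt n/8+n^{1/3})|Y|$$
cross edges. This is a contradiction.

Lemma 8 also shows that $G$ is dense w.o.p. Together with Proposition 10, for any fixed $\gamma_0\in(0,10^{-4}]$ this gives
$$Z-Z_{\rm sp}=(1+o(1))\sum_{\{V_1,V_2\}:\,|\gamma|\le\gamma_0}Z(V_1,V_2)+o(Z).\tag{19}$$

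By symmetry, each $\Phi_j$ is even in $\gamma$. We check that $\Phi_0''(0)<0$. Put $\psi(t)=t-\frac12t\log t$ and $\bar x=x/z$. Since $x$ is a critical point of $\mathcal B$,
$$\Phi_0'(\gamma)=z\big[\rho_1\psi(\bar x_{11})-\rho_2\psi(\bar x_{22})-2\gamma\psi(\bar x_{12})\big].$$
At $\gamma=0$ we have $\bar x_{12}'=0$ and
$$\bar x_{11}'=-\bar x_{22}'=\frac{2\kappa\bar a(\bar b^2-\bar a^2)}{1+2\kappa\bar a^2}\in[0,2\kappa\theta].$$
Using $-\log\bar a\le2\kappa$, we get
$$\Phi_0''(0)/z=2\psi(\bar a)+\psi'(\bar a)\bar x_{11}'-2\psi(\bar b)\le2\theta(1+\kappa)+\kappa\theta(1+2\kappa)-1.94<-1.$$

Choose $\gamma_0$ small. Apply Corollary 14 with $J=4$, and then Laplace's method. The main contribution comes from $|V_1|=n/2+O(n^{1/4})$, where $\binom n{|V_1|}\sim2^n\sqrt{2/(\pi n)}$. So the sum in (19) is asymptotic to
$$E^{\rm ord}=\frac{2^nn^{-1/4}}{\sqrt{|\Phi_0''(0)|}}\exp\Big(\sum_{j=0}^3\Phi_j(0)\,n^{(3-j)/2}\Big).$$
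Thus $Z-Z_{\rm sp}=E^{\rm ord}+o(Z)$ for $\kappa\ge9.3$. For $\kappa\le\kappa_*-\delta$, and in particular for $\kappa\le9.4$, Proposition 10 shows that $1-Z_{\rm sp}/Z$ is negligible.

**The sparse graphs.** Let $E^{\rm dis}=\exp(\sum_{j\le3}\Phi_jn^{(3-j)/2})$, with the one-class coefficients. If $Z_{\rm sp}\ge Z/n$, then $Z_{\rm sp}\sim E^{\rm dis}$ by Corollary 14.

Otherwise, choose $z_1<z$ at which $Z_{\rm sp}=Z/n$. At $z_1$ we have $\kappa\ge9.3$ and $E^{\rm dis}/E^{\rm ord}\sim1/n$. For $\kappa\ge9.3$ the constant solution satisfies $x<0.27z$, so
$$z\,\partial_z\log(E^{\rm dis}/E^{\rm ord})=n^{3/2}\big(x/2-(a+b)/4\big)+O(n)<0.$$
Hence $E^{\rm dis}=o(Z)$ at $z$. In both cases $Z_{\rm sp}=E^{\rm dis}+o(Z)$.

**Conclusion.** Multiply by the factor in (1), substitute $z=c/(1-c\varepsilon)$, and expand in $\varepsilon$. This turns $E^{\rm dis}$ and $E^{\rm ord}$ into $\Pi_n^{\rm dis}$ and $\Pi_n^{\rm ord}$, up to factors $1+o(1)$.

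The coefficient of $n^{3/2}$ is $\mathcal B(x)-c/2$, where $\mathcal B(x)=\frac12\langle x\rangle+\frac\zeta3t(K_3,x)$. The coefficient of $n$ is $\Omega(x)+c\langle x\rangle/2-c^2/4$, plus $\log2$ in the ordered case. These are the formulas of Section 1.2.

The expansion to all orders follows from Corollary 14, because $1-Z_{\rm sp}/Z$ is negligible in that range. ∎

### Proof of Theorem 2

The quantity $s(x/c)^3$ increases from $0$ to $1$ with $s$. If $c>c_*$, it equals $(1-c_*^2/c^2)\eta_0$ when $\zeta c^2=c_*^2$. So the hypothesis says exactly that $\zeta c^2<c_*^2$.

Differentiation gives $s\partial_sf_0=sx^3/6$ and $(s\partial_s)^2f_0=\sigma^2>0$. Hence a minimizer $r_n$ in the theorem tends to $s$, and $r\partial_r\log\Pi_n^{\rm dis}=k$ at $r=r_n$.

Let $\mathbb P'$ be the free model with $\varepsilon z=p/(1-p)$ and parameter $r_n$. Apply Theorem 1 at $r_ne^{tn^{-3/4}}$, for fixed real $t$. This gives
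$$\mathbb E'e^{t(X-k)n^{-3/4}}\to e^{\sigma^2t^2/2}.$$
So $(X-k)n^{-3/4}$ is asymptotically normal under $\mathbb P'$, with variance $\sigma^2$.

To obtain a local limit theorem, let $G\sim\mathbb P'$ and $G^+=G\cup G_0$, where $G_0\sim G(n,\varepsilon)$ is independent. Given $G^+$, the graph $G\subseteq G^+$ has weight proportional to $z^{|G|}r_n^{X(G)}$. Call a triangle *isolated* if it shares no edge with another triangle. Given $G^+$, each isolated triangle of $G^+$ lies in $G$ independently of everything else, with probability bounded away from $0$ and $1$.

Couple $G\subseteq G_1\sim G(n,\varepsilon z)$, independently of $G_0$. The triangles of $G_0$ that are isolated in $G_0\cup G_1$ are isolated in $G^+$. Their number has mean $\Theta(n^{3/2})$. Resampling a pair $e$ changes its state with probability $O(\varepsilon)$, and changes this number by $O(1+D_e(G_0\cup G_1))$. So the variance is $O(n^{3/2})$ by the Efron–Stein inequality.

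By Chebyshev's inequality, there is therefore $\delta>0$ with
$$|\mathbb E'e^{itX}|\le e^{-\delta t^2n^{3/2}}+O(n^{-3/2})\qquad(|t|\le\pi).$$
Fourier inversion and the central limit theorem give, uniformly in $j$,
$$\mathbb P'(X=j)=(2\pi\sigma^2n^{3/2})^{-1/2}\big(e^{-(j-k)^2/(2\sigma^2n^{3/2})}+o(1)\big).$$
Finally, $\mathbb P(X=j)=r_n^{-j}\,\mathbb E[r_n^X]\,\mathbb P'(X=j)$. Taking $j=k$ gives the formula for $\mathbb P(X=k)$. Summing over $j\le k$ multiplies it by $(1+o(1))/\zeta$. ∎

### Proof of Theorem 3

Take $s=0$ and put $L_n(c)=\log(\Pi^{\rm ord}_n/\Pi^{\rm dis}_n)$. The proof of Theorem 1 shows that, for $c$ near $c_*$,
$$\mathbb P(G\text{ is dense})=(1+e^{-L_n(c)})^{-1}+o(1).\tag{20}$$
By Proposition 10, outside a negligible event, a dense $G$ has a partition with at most $n\Delta/2<0.002|G|$ inner edges. Then $\mathrm{MC}(G)\ge0.99$.

**Part 1.** At $c_*$ we have $g_0=f_0$ by (Q2). Also $4.34<c_*<4.35$ and $1.15<x<1.16$, so
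$$f_1\le-\frac{3.18^2}4+\frac{1.16^6}{24}<-2.4.$$
The matrix $M$ has real eigenvalues, trace in $[0,2\kappa\theta]$, and $|\det M|\le\kappa^2\theta$. Its eigenvalues therefore have modulus at most $0.13$, and $\operatorname{tr}\ell(M)<0.01$. Since $b\ge0.97c_*$,
$$g_1\ge\log2-1.001\,c_*^2/8-0.005>-1.7.$$
Hence $L_n(c_*)\ge0.7n-O(\sqrt n)$, and (20) proves part 1.

**Part 2.** For $c=c_*+o(1)$ we have $L_n'(c)=(\mu+o(1))n^{3/2}$, where $\mu=(a+b-2x)/(4c_*)>0$. So $L_n$ has a zero $c_n=c_*-d\varepsilon+O(\varepsilon^2)$, and $L_n(c_n+\tau n^{-3/2})\to\mu\tau$. Put $p_n=c_n/\sqrt n$. By (20), the probability that $G$ is dense has the stated limit.

It remains to find the maximum cut in the sparse model, which is regular in this window. Let $\bar A$ have off-diagonal entries $A_{uv}-\varepsilon x$ and zero diagonal. Expand $\mathbb E\operatorname{tr}\bar A^6$ over closed walks.

Walks on six distinct vertices contribute $O(n^3|m(C_6)|)=O(n^{5/2})$, by Proposition 13. Any other type of walk, with $v$ vertices and $e$ distinct edges, contributes $O(n^{v-e/2})$ by domination. This is $O(n^{5/2})$, because either $v=5$ and $e\ge5$, or $v\le4$ and $e\ge v-1$.

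So $\|\bar A\|=o(\sqrt n)$ with high probability, which gives $\mathrm{MC}(G)=\frac12+o(1)$. ∎
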